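\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{Volume, Scalar Curvature and Short Closed Geodesics in Dimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gromov asked whether the volume of a closed Riemannian manifold controls the length of its shortest closed geodesic. We show that it does for every closed three-manifold of nonnegative scalar curvature other than the three-sphere. More generally, if a closed three-manifold is not simply connected and $\Scal\ge-\Lambda$, then it has a closed geodesic of length at most $C(\vol^{1/3}+\Lambda\vol)$, with $C$ an absolute constant. The cases not covered by the systolic inequality include $S^2\times S^1$ and its connected sums.

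The main step concerns surfaces. A stable minimal surface whose intrinsic balls have small area is a chain of small annuli and discs, so it is swept out by short closed curves, however large its total area may be. The same step extends Croke's inequality for two-spheres to three-manifolds with nonnegative scalar curvature and $\pi_2\neq0$.
\end{abstract}

\section{Introduction}

This paper is concerned with upper bounds for the length $\ell(M)$ of the shortest nonconstant closed geodesic of a closed connected Riemannian manifold $M$. We begin with the background of the problem (see \cite{BM} for a survey).

\head{Closed Geodesics and Volume.}
Let $\sys(M)$ be the least length of a noncontractible loop, so that $\ell(M)\le\sys(M)$. The manifold $M^n$ is \emph{essential} if its fundamental class has nonzero image under some map to an aspherical space. Gromov \cite{Gr} proved that $\sys(M)\le C_n\vol(M)^{1/n}$ for essential manifolds, and asked whether
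\begin{equation}\label{e-gromov}
\ell(M)\le C_n\vol(M)^{1/n}
\end{equation}
holds for all closed manifolds. Croke \cite{Cr} proved this for the two-sphere, which completed the case of surfaces.

The orientable three-manifolds that are not essential are $S^3$ and the connected sums of copies of $S^2\times S^1$. On these, a short closed geodesic cannot in general be found by minimization. \'Alvarez Paiva asked specifically about $S^3$ and $S^2\times S^1$; see \cite[Question 8.8.2]{BM}.

\head{Purpose and Main Results.}
We prove \eqref{e-gromov} for all closed three-manifolds of nonnegative scalar curvature except $S^3$. It follows from the inequality
\begin{equation}\label{e-main}
\ell(M)\le C\left(\vol(M)^{1/3}+\Lambda\vol(M)\right),
\end{equation}
which holds whenever $\pi_1(M)\neq1$ and $\Scal\ge-\Lambda$ with $\Lambda\ge0$. As far as we know, \eqref{e-gromov} was not previously known on $S^2\times S^1$ even for metrics of positive scalar curvature.

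Three further statements are obtained. In \eqref{e-main} the total volume can be replaced by the volumes of balls. If $b_1(M)>0$ and $\Scal\ge0$, then the stronger inequality
\[
\ell(M)^2\sys(M)\le C\vol(M)
\]
holds. Finally, if $\pi_2(M)\ne0$ and $\Scal\ge0$, then there is a \emph{contractible} closed geodesic of length at most $C\sqrt{\sigma}$, where $\sigma$ is the least area of a noncontractible sphere. The precise statements are Theorems \ref{t-main} and \ref{t-sphere}.

\head{Difficulties.}
It is natural to look for a homologically nontrivial surface of small area, sweep it out by short closed curves, and apply Birkhoff's minimax principle. Each of the first two steps fails as stated.
\begin{enumerate}
\item Small volume and large systole do not provide a nontrivial surface of small area. This is the systolic freedom of $S^2\times S^1$ found by B\'erard-Bergery and Katz \cite{BK}. We bound instead the area of the \emph{intrinsic} balls of a minimizing surface, one sheet at a time.
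\item A sphere of small area need not be swept out by short closed curves. The obstruction is a junction of three long thin legs (see \cite{LNR}). We show that stability excludes such junctions, and that nothing else can go wrong.
\end{enumerate}

\head{Two Limitations.}
Our results fall short of a full answer to Gromov's question in dimension three. They say nothing about $S^3$, and they need a lower bound on the scalar curvature. The curvature bound is used only in the second variation formula for one minimal surface.

\head{Related Work.}
Inequality \eqref{e-gromov} is known for convex hypersurfaces \cite{Cr,Tr}. Without curvature assumptions it is known with geodesic loops \cite{Sa} or stationary geodesic nets \cite{NR} in place of closed geodesics. Liokumovich and Zhou \cite{LZ} swept out three-manifolds of positive Ricci curvature by $1$-cycles of length at most $C\vol^{1/3}$. Such cycles need not be connected, so they yield nets rather than closed geodesics.

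The closest earlier result is due to Liokumovich, Maximo and Rotman \cite{LMR}. They bound $\ell(M)$ for three-manifolds, including $S^3$, in terms of a \emph{positive} lower bound for the scalar curvature. The idea of combining minimal surfaces with the disc contraction theorem of \cite{LNR} appears in their work. The use of stability goes back to Schoen and Yau \cite{SY}, and its combination with volumes of balls is in the spirit of Guth \cite{Gu1}. Our test function argument is a variant of one used by Pogorelov \cite{Po}, Colding and Minicozzi \cite{CM}, and Castillon \cite{Ca}.

\head{Outline.}
The minimax principle is recalled in \S\ref{s-loops}. Short sweepouts of stable surfaces are constructed in \S\ref{s-surf}, and \S\ref{s-min} produces surfaces to which the construction applies. The main theorems are assembled in \S\ref{s-all}, and two examples follow in \S\ref{s-ex}. All metrics are smooth.

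\section{Families of Short Loops}\label{s-loops}

Let $X$ be a closed Riemannian manifold. By a \emph{$b$-sweepout} in $X$ we mean a continuous map $F:[0,1]\times S^1\to X$ such that every loop $F(s,\cdot)$ has length at most $b$, and such that one of the following holds:
\begin{itemize}
\item $F(0,\cdot)=F(1,\cdot)$, in which case we regard $F$ as a map of $T^2$;
\item $F(0,\cdot)$ and $F(1,\cdot)$ are constant, in which case we regard $F$ as a map of $S^2$.
\end{itemize}

\head{The Minimax Principle.}
The following lemma is classical \cite{Bi}. We include the proof by the discrete action on geodesic polygons, as in \cite[\S16]{Mi}.

\begin{lemma}\label{l-minimax}
If a $b$-sweepout represents a nonzero class in $H_2(X;\mathbb Z)$, then $\ell(X)\le b$. If a $b$-sweepout defined on $S^2$ is not null-homotopic, then $X$ has a nonconstant contractible closed geodesic of length at most $b$.
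\end{lemma}

\begin{proof}
Let $\iota$ be smaller than the convexity radius of $X$. Replace the loops by sufficiently fine inscribed geodesic polygons, and reparametrize these with constant speed. This is a homotopy of $F$, and the new loops have length at most $b$.

Choose $N$ with $b/\sqrt N<\iota$. On $X^N$, with indices modulo $N$, put
\[
E(x)=N\sum_k d(x_k,x_{k+1})^2 .
\]
The set $\{E\le b^2\}$ is compact and $E$ is smooth near it. Its points are geodesic polygons of length at most $\sqrt E$. The critical points of $E$ are the solutions of
\[
\exp_{x_k}^{-1}x_{k-1}+\exp_{x_k}^{-1}x_{k+1}=0\quad\text{for all }k,
\]
that is, the closed geodesics, and their length is $\sqrt E$. Sampling our loops at the times $k/N$ gives a homotopic family in $\{E\le b^2\}$.

Suppose that $E$ has no critical value in $(0,b^2]$. The negative gradient flow fixes the constant polygons and moves the whole family into $\{E<\iota^2\}$ in finite time. Each polygon can then be contracted to its vertex $x_0$ along radial geodesics. Hence $F$ is homotopic to a map that factors through a circle or an interval. In the first case it is trivial in homology, and in the second it is null-homotopic.

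For the second assertion, apply this argument in those components of $\{E\le b^2\}$ that consist of contractible polygons.
\end{proof}

\head{Discs and Annuli.}
We use the following theorem of Liokumovich, Nabutovsky and Rotman \cite{LNR}.
\begin{quote}
\emph{There is an absolute constant $C_0$ with the following property. If $D$ is a Riemannian disc and $p\in\partial D$, then $\partial D$ can be contracted to $p$ through loops in $D$, based at $p$, of length at most
$C_0\bigl(|\partial D|+\diam D+\sqrt{\area D}\bigr)$.}
\end{quote}
Here $|\cdot|$ denotes length and the diameter is intrinsic. The boundary may be piecewise smooth, since corners can be rounded off.

Call a compact Riemannian disc or annulus $P$ with piecewise smooth boundary a \emph{block} if $\area P\le1$, $|\partial P|\le80$, and every point of $P$ is within intrinsic distance $20$ of $\partial P$. Set $C_1=281C_0+320$.

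\begin{lemma}\label{l-block}
The boundary of a disc block is contractible in the block through loops of length at most $C_1$. The two boundary curves of an annular block are homotopic in the block through such loops.
\end{lemma}

\begin{proof}
A disc block has diameter at most $80$, so the theorem above applies directly.

Let $P$ be an annular block with boundary curves $\alpha$ and $\beta$, oriented so as to be homotopic. The closed $20$-neighborhoods of $\alpha$ and $\beta$ cover the connected set $P$, so they meet. Hence a shortest arc $c$ from $\alpha$ to $\beta$ has length at most $40$. Cutting along $c$ gives a disc $D$ with boundary $\alpha c\beta^{-1}c^{-1}$. We have $|\partial D|\le160$, and every point of $D$ is within distance $20$ of $\partial D$, so $\diam D\le120$.

Let $\eta_s$ be a based contraction of $\partial D$ through loops of length at most $281C_0$. Inserting a path followed by its reverse, deform $\alpha$ into
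\[
(\alpha c\beta^{-1}c^{-1})\,(c\beta c^{-1}).
\]
Contract the first factor by means of $\eta_s$. Finally, deform $c\beta c^{-1}$ into $\beta$ by retracting $c$. No loop is longer than $C_1$.
\end{proof}

These homotopies have degree $\pm1$ relative to the boundary, because $H_2(P,\partial P)\to H_1(\partial P)$ is injective. Any two parametrizations of an oriented simple closed curve are joined by a family of parametrizations. The homotopies for adjacent blocks can therefore be concatenated. We conclude that \emph{a torus made of a cycle of annular blocks, or a sphere made of a chain of annular blocks and two disc blocks, has a $C_1$-sweepout of degree $\pm1$.}

\section{Stable Surfaces with Small Balls}\label{s-surf}

In this section $\Sigma$ is a closed connected oriented Riemannian surface with Gauss curvature $K$. Distances and closed balls $B(x,t)$ are those of $\Sigma$. We assume that there is $\lambda\ge0$ such that
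\begin{equation}\label{e-stable}
\int_\Sigma|\nabla f|^2+(K+\lambda)f^2\ge0\qquad\text{for all Lipschitz }f,
\end{equation}
and
\begin{equation}\label{e-small}
(1+\lambda)\area B(x,20)\le\tfrac1{100}\qquad\text{for all }x\in\Sigma .
\end{equation}
No assumption is made on the total area or on the genus.

\head{Small Diameter.}
Suppose first that $\diam\Sigma<20$, so that $\Sigma=B(x,20)$. Taking $f=1$ in \eqref{e-stable} gives $2\pi\chi(\Sigma)\ge-\frac1{100}$, so $\Sigma$ is a sphere or a torus.

A small circle divides a sphere into two disc blocks. On a torus, a shortest noncontractible closed geodesic is simple and has length at most $2\diam\Sigma<40$. Cutting along it gives one annular block. In either case $\Sigma$ has a $C_1$-sweepout of degree $\pm1$.

Until the statement of Theorem \ref{t-surf} we assume that $\diam\Sigma\ge20$.

\head{The Topology of Balls.}
Fix $x\in\Sigma$. Let $L(t)$ be the length of $\partial B(x,t)$, let $\chi(t)$ be the Euler characteristic of $B(x,t)$, and let $G(t)=\int_{B(x,t)}K$. We use the theorem of Fiala and Hartman \cite{Fi,Ha}, for which see also \cite[Chapter 4]{SST} and \cite{Ca}. For almost every $t$ below the maximal distance from $x$, the ball $B(x,t)$ is a compact surface bounded by finitely many disjoint piecewise smooth simple closed curves. Moreover, in the sense of distributions,
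\begin{equation}\label{e-fiala}
L'(t)\le2\pi\chi(t)-G(t).
\end{equation}
The maximal distance from $x$ is at least $10$, so this applies for $t\le2$.

\begin{lemma}\label{l-ball}
For each $x\in\Sigma$ there is $t\in(1,2)$ such that $B_x:=B(x,t)$ is a disc or an annulus with piecewise smooth boundary, and $|\partial B_x|\le\frac1{10}$.
\end{lemma}

\begin{proof}
Let $\varphi(t)$ be $1$ for $t\le1$, $\cos\frac{\pi(t-1)}2$ for $1\le t\le2$, and $0$ for $t\ge2$. The function $w=-(\varphi^2)'$ equals $\frac\pi2\sin\pi(t-1)$ on $[1,2]$ and vanishes elsewhere. It is a Lipschitz probability density.

Put $f=\varphi(d(x,\cdot))$ and $A=\area B(x,2)=\int_0^2L\,dt$. By Fubini's theorem and \eqref{e-fiala},
\[
\int_\Sigma Kf^2=\int Gw\,dt\le2\pi\int\chi w\,dt+\int Lw'\,dt .
\]
Since $|\varphi'|^2\le\pi^2/4$ and $|w'|\le\pi^2/2$, inequality \eqref{e-stable} gives
\[
2\pi\int\chi w\,dt\ge-(8+\lambda)A\ge-\tfrac8{100}.
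\]
Let $m$ be the measure of $\{\chi\ge0\}$ with respect to $w\,dt$. The ball is connected and has nonempty boundary, so $\chi(t)$ is an integer not exceeding $1$. Therefore
\[
m-(1-m)\ge\int\chi w\,dt\ge-\tfrac1{50},
\]
and $m\ge0.49$. The set $\{L>\frac1{10}\}$ has measure at most $\frac\pi2\cdot10A<0.16$. So there is a set of $t$ of positive measure on which $\chi(t)\ge0$ and $L(t)\le\frac1{10}$. A connected oriented surface with nonempty boundary and $\chi\ge0$ is a disc or an annulus.
\end{proof}

\head{Following the Tube.}
We now pass from these local pictures to a global one. Call a co-oriented piecewise smooth simple closed curve \emph{admissible} if it has length at most $\frac1{10}$ and does not bound, on its negative side, a disc of diameter at most $4$. Here diameters are measured with the distance of $\Sigma$.

\begin{lemma}\label{l-start}
There is a curve $\gamma_0$ that is admissible with both co-orientations.
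\end{lemma}

\begin{proof}
Take a minimizing geodesic of length $20$ with midpoint $x$. It meets $\partial B_x$ in exactly two points, and at each it passes between the interior and the exterior of $B_x$. These points are more than $2$ apart, so they lie on different components of $\partial B_x$. Let $\gamma_0$ be one of these components.

The geodesic crosses $\gamma_0$ exactly once, and the crossing point divides it into two minimizing arcs, each longer than $8$. Any disc bounded by $\gamma_0$ contains one of these arcs, and so has diameter greater than $4$.
\end{proof}

Fix a finite $\frac12$-dense set $Z\subset\Sigma$, together with balls $B_z$, $z\in Z$, as in Lemma \ref{l-ball}. For each admissible curve $\gamma$ choose $z=z(\gamma)\in Z$ within distance $\frac12$ of $\gamma$. Then $\gamma$ lies in the interior of $B_z$. Since $B_z$ is planar, $\gamma$ divides it into two parts. Let $P(\gamma)$ be the closed part on the positive side of $\gamma$.

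\begin{lemma}\label{l-step}
The surface $P(\gamma)$ is a block. If it is an annulus, then its second boundary curve $\gamma'$ is a component of $\partial B_z$, and $\gamma'$ is admissible when co-oriented outward from $P(\gamma)$.
\end{lemma}

\begin{proof}
The part of $B_z$ on the negative side of $\gamma$ has diameter at most $4$, so by admissibility it is not a disc. It therefore contains a component of $\partial B_z$. As $\partial B_z$ has at most two components, the planar surface $P(\gamma)$ is bounded by $\gamma$ and at most one other curve. Thus it is a disc or an annulus.

Its area is at most $\frac1{100}$ and its boundary has length at most $\frac15$. Any point of $P(\gamma)$ is joined to $\gamma$ by a path in $\Sigma$ of length at most $4$. This path stays in $P(\gamma)$ until it first meets $\partial P(\gamma)$. Hence $P(\gamma)$ is a block.

Suppose that $P(\gamma)$ is an annulus and that $\gamma'$ bounds a disc $D$ of diameter at most $4$ on its negative side. The set $P(\gamma)\setminus\gamma'$ is connected, meets the interior of $D$, and misses $\partial D$. So $P(\gamma)\subset D$. The rest of $D$ is then a disc bounded by $\gamma$, on the negative side of $\gamma$, of diameter at most $4$. This contradicts the admissibility of $\gamma$.
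\end{proof}

Starting from $\gamma_0$, put $\gamma_{i+1}=\gamma_i'$ as long as $P(\gamma_i)$ is an annulus. For $i\ge1$ the curves $\gamma_i$ belong to a finite set, that of the co-oriented components of the $\partial B_z$. So either the process stops at a disc, or some co-oriented curve is repeated. Run the process once for each co-orientation of $\gamma_0$.

If one of the two runs has $\gamma_i=\gamma_j$ with $i<j$, glue disjoint copies of $P(\gamma_i),\dots,P(\gamma_{j-1})$ cyclically along their boundary curves. Call the result $\Sigma'$. If both runs stop, glue copies of all the blocks of both runs into a chain, which has a disc at each end, and call this $\Sigma'$ instead.

The inclusions of the blocks define a map $\Sigma'\to\Sigma$. Along each gluing curve the two adjacent blocks lie on opposite sides, so this map is a local homeomorphism. Since $\Sigma'$ is compact, it is a finite covering. In particular $\Sigma'$ is orientable, so it is a torus in the first case and a sphere in the second. By \S\ref{s-loops}, it has a $C_1$-sweepout of degree $\pm1$. If $\Sigma$ is a sphere, then the covering is a homeomorphism.

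Together with the case of small diameter, this proves the following theorem.

\begin{theorem}\label{t-surf}
Let $\Sigma$ be a closed connected oriented surface satisfying \eqref{e-stable} and \eqref{e-small}. Then $\Sigma$ is a sphere or a torus, and it has a $C_1$-sweepout of nonzero degree. If $\Sigma$ is a sphere, the sweepout is defined on $S^2$ and has degree $\pm1$.
\end{theorem}

It will be used in the following scale-invariant form. \emph{Suppose that \eqref{e-stable} holds, that $a>0$ satisfies $\lambda a\le\frac1{200}$, and that every ball of radius $20\sqrt{200a}$ has area at most $a$. Then the conclusion holds with $C_1\sqrt{200a}$ in place of $C_1$.} Indeed, dividing lengths by $\sqrt{200a}$ replaces $a$ by $\frac1{200}$ and $\lambda$ by $200a\lambda\le1$, so that \eqref{e-small} is satisfied.

\section{Minimizing Surfaces in Three-Manifolds}\label{s-min}

From now on $M$ is a closed connected Riemannian three-manifold with $\Scal\ge-\Lambda$, where $\Lambda\ge0$. Let $V(R)$ be the supremum of the volumes of the balls of radius $R$ in $M$.

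\head{Stability.}
Let $\Sigma$ be a closed two-sided stable minimal surface immersed in $M$, with unit normal $\nu$ and second fundamental form $\mathrm{II}$. The Gauss equation gives
\[
\operatorname{Ric}(\nu,\nu)+|\mathrm{II}|^2=\tfrac12\Scal-K+\tfrac12|\mathrm{II}|^2 .
\]
As in \cite{SY}, the second variation of area then yields
\begin{equation}\label{e-second}
\int_\Sigma|\nabla f|^2+Kf^2\ge\frac12\int_\Sigma\Scal\,f^2 .
\end{equation}
Thus \eqref{e-stable} holds with $\lambda=\Lambda/2$.

\head{The Area of One Sheet.}
Assume for the rest of this section that $M$ is oriented and $b_1(M)>0$. Then $H_2(M;\mathbb Z)\cong H^1(M;\mathbb Z)$ is nonzero and torsion free. By the existence and regularity theory for codimension one currents \cite{Fe}, a nonzero class has a mass-minimizing representative
\[
T=\sum_i m_i\Sigma_i .
\]
The $m_i$ are positive integers, and the $\Sigma_i$ are disjoint, closed, connected, oriented, embedded, stable minimal surfaces. Each $\Sigma_i$ is homologically nontrivial, since otherwise it could be deleted from $T$. Put $\Sigma=\Sigma_1$.

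The current $T$ may pass through a ball of $M$ many times. The next lemma estimates each passage separately.

\begin{lemma}\label{l-sheet}
If $0<R\le\frac12\sys(M)$, then every intrinsic ball of radius $R/2$ in $\Sigma$ has area at most $2V(R)/R$.
\end{lemma}

\begin{proof}
Let $x\in\Sigma$, and let $U_t$ be the open ball of radius $t$ about $x$ in $M$. Subdivide a loop in $U_R$ finely and join the subdivision points to $x$ by minimizing geodesics. This writes the loop as a product of loops of length less than $2R$. Hence it is contractible in $M$, and its intersection number with $T$ is zero.

Counting intersections along paths therefore defines a locally constant function
\[
u:U_R\setminus\operatorname{spt}T\to\mathbb Z
\]
that increases by $m_i$ when $\Sigma_i$ is crossed in the positive direction. Let $S$ be the component of $\Sigma\cap U_R$ through $x$. The function $u$ has a constant value $k$ along the negative side of $S$. Put $\Omega=\{u\le k\}$.

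The boundary of $\Omega$ in $U_R$ is a union of components of $\operatorname{spt}T\cap U_R$, one of which is $S$. On each of them the outward normal of $\Omega$ is the positive normal of $T$. So the cycle
\[
T'=T-\partial[\![\Omega\cap U_t]\!]
\]
is homologous to $T$, and its multiplicity along $\partial\Omega\cap U_t$ is one less than that of $T$. For almost every $t<R$ its mass satisfies
\[
\mathbf M(T')\le\mathbf M(T)-\area(\partial\Omega\cap U_t)+\area(\partial U_t).
\]
Since $T$ is minimizing, $\area(S\cap U_t)\le\area(\partial U_t)$.

By the coarea formula we may take $t\in(R/2,R)$ with $\area(\partial U_t)\le2V(R)/R$. The intrinsic ball of radius $R/2$ about $x$ is contained in $S\cap U_t$.
\end{proof}

Combining this estimate with \S\ref{s-loops} and \S\ref{s-surf} gives the following result.

\begin{theorem}\label{t-betti}
Let $M$ be oriented with $b_1(M)>0$. Let $0<R\le\frac12\sys(M)$ and $a=2V(R)/R$. If
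\[
\Lambda a\le\frac1{100}\qquad\text{and}\qquad a\le\frac{R^2}{320000},
\]
then $\ell(M)\le C_1\sqrt{200a}$.
\end{theorem}

\begin{proof}
The second hypothesis says that $20\sqrt{200a}\le R/2$. By \eqref{e-second} and Lemma \ref{l-sheet}, the scale-invariant form of Theorem \ref{t-surf} applies to $\Sigma$. It gives a $C_1\sqrt{200a}$-sweepout in $M$ that represents a nonzero multiple of $[\Sigma]$. This class is nonzero because $H_2(M;\mathbb Z)$ is torsion free. Now apply Lemma \ref{l-minimax}.
\end{proof}

\section{Assembling the Estimates}\label{s-all}

When $b_1(M)=0$ we use two known results about the filling radius. The first is Gromov's inequality $\sys(M)\le6\operatorname{FillRad}(M)$ for essential manifolds \cite{Gr}. The second is Guth's theorem \cite{Gu2} that $\operatorname{FillRad}(M)\ge R$ implies $V(R)\ge\delta R^3$, where $\delta>0$ is an absolute constant.

\begin{theorem}\label{t-main}
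There are absolute constants $C,\varepsilon>0$ such that the following statements hold for every closed connected Riemannian three-manifold $M$ with $\pi_1(M)\ne1$ and $\Scal\ge-\Lambda$, where $\Lambda\ge0$.
\begin{enumerate}
\item If $r>0$ and $(1+\Lambda r^2)V(r)\le\varepsilon r^3$, then $\ell(M)\le r$.
\item $\ell(M)\le C\bigl(\vol(M)^{1/3}+\Lambda\vol(M)\bigr)$.
\item If $b_1(M)>0$ and $\Lambda\vol(M)\le\varepsilon\sys(M)$, then $\ell(M)^2\sys(M)\le C\vol(M)$.
\end{enumerate}
In particular, $\ell(M)\le C\vol(M)^{1/3}$ for every closed three-manifold of nonnegative scalar curvature that is not diffeomorphic to $S^3$.
\end{theorem}

\begin{proof}
A closed nonorientable three-manifold has $b_1>0$, because its Euler characteristic vanishes. Its orientation cover then also has $b_1>0$. Passing to this cover at most doubles $V$ and $\vol$, and it does not decrease $\sys$ or $\ell$. After adjusting the constants we may therefore assume that $M$ is oriented.

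\emph{Statement 1.} Suppose that $\ell(M)>r$, so that $\sys(M)>r$. If $b_1(M)>0$, take $R=r/2$ in Theorem \ref{t-betti}. Then
\[
a\le\frac{4\varepsilon r^2}{1+\Lambda r^2},
\]
so $\Lambda a\le4\varepsilon$ and $a\le16\varepsilon R^2$. For small $\varepsilon$ the theorem applies and gives $\ell(M)\le C_1\sqrt{800\varepsilon}\,r\le r$, a contradiction.

If $b_1(M)=0$, then the prime decomposition of $M$ has an irreducible summand $N$ with $\pi_1(N)\ne1$. If $\pi_1(N)$ is infinite, then $N$ is aspherical. If it is finite, then $[N]$ generates the nontrivial cyclic group $H_3(\pi_1(N);\mathbb Z)$. In both cases $N$ is essential, and so is $M$, which maps onto $N$ with degree one. The two results quoted above give $V(r)\ge\delta(r/6)^3$. This is again a contradiction for small $\varepsilon$.

\emph{Statement 2.} Put $r=C(\vol(M)^{1/3}+\Lambda\vol(M))$. Then
\[
(1+\Lambda r^2)V(r)\le(C^{-3}+C^{-1})r^3,
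\]
and Statement 1 applies when $C$ is large.

\emph{Statement 3.} Take $R=\frac12\sys(M)$. Then $a\le4\vol(M)/\sys(M)$, so $\Lambda a\le4\varepsilon\le\frac1{100}$. If $a\le R^2/320000$, then Theorem \ref{t-betti} gives $\ell(M)^2\le200C_1^2a$. Otherwise
\[
\ell(M)^2\le\sys(M)^2=4R^2<1280000\,a .
\]
In both cases $\ell(M)^2$ is at most an absolute constant times $\vol(M)/\sys(M)$.

The last assertion follows from Statement 2 and Perelman's proof of the Poincar\'e conjecture.
\end{proof}

The argument applies as well to spheres that minimize area in a homotopical sense. It then produces a contractible geodesic.

\begin{theorem}\label{t-sphere}
Let $M$ be a closed Riemannian three-manifold with $\pi_2(M)\neq0$ and $\Scal\ge-\Lambda$, where $\Lambda\ge0$. Let $\sigma$ be the infimum of the areas of the smooth maps $S^2\to M$ that are not null-homotopic. If $\Lambda\sigma\le\frac1{100}$, then $M$ has a nonconstant contractible closed geodesic of length at most $C_1\sqrt{200\sigma}$.
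\end{theorem}

\begin{proof}
By a theorem of Meeks and Yau \cite{MY}, the infimum is attained by an immersion $h:S^2\to M$, which is an embedding or a double cover of an embedded projective plane. Its normal bundle is trivial because $S^2$ is simply connected. It is stable because nearby maps are not null-homotopic either.

The induced metric on $S^2$ therefore satisfies \eqref{e-stable} with $\lambda=\Lambda/2$, and its total area is $\sigma$. The scale-invariant form of Theorem \ref{t-surf}, with $a=\sigma$, gives a $C_1\sqrt{200\sigma}$-sweepout $S^2\to S^2$ of degree $\pm1$. Its composition with $h$ is not null-homotopic, so the second part of Lemma \ref{l-minimax} applies.
\end{proof}

If $\Scal\ge2$, then \eqref{e-second} with $f=1$ gives $\sigma\le4\pi$. For manifolds with $\pi_2\ne0$, Theorem \ref{t-sphere} thus recovers the bound of \cite{LMR}, with a different constant, and shows that the geodesic can be taken contractible.

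\section{Examples}\label{s-ex}

\head{Round Products.}
Let $M$ be the product of a round sphere of radius $\rho$ and a circle of length $L\ge2\pi\rho$. Then
\[
\ell(M)=2\pi\rho,\qquad\sys(M)=L,\qquad\vol(M)=4\pi\rho^2L,\qquad\sigma=4\pi\rho^2 .
\]
Hence $\ell^2\sys=\pi\vol$ and $\ell=\sqrt{\pi\sigma}$ for all such $\rho$ and $L$. So Statement 3 of Theorem \ref{t-main} and Theorem \ref{t-sphere} are sharp up to their constants. With $\rho=L^{-1/2}$ and $L\to\infty$, the volume is constant while the systole diverges. This is why the systolic inequality cannot give the result.

\head{Three-Legged Spheres.}
Let $\Sigma$ be a sphere made of three thin capped tubes of length $10$ joined at a small junction. Its area can be made arbitrarily small. Every ball of radius $t\in(1,2)$ centered in the junction is a pair of pants, so the conclusion of Lemma \ref{l-ball} fails. Consequently \eqref{e-stable} can hold only if $(1+\lambda)\area\Sigma>\frac1{100}$.

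The slices of the product $\Sigma\times S^1$ are nevertheless area minimizing. Thus minimality alone does not exclude such junctions, and the argument of \S\ref{s-surf} does need the bound on the scalar curvature.

\section{Conclusions and Open Questions}

We have shown that, in the presence of a lower bound for the scalar curvature, volume controls the shortest closed geodesic of every closed three-manifold that is not simply connected. The proof rests on Theorem \ref{t-surf}, which converts a local area bound on a stable surface into a global sweepout by short loops.

The three-sphere remains to be treated, even for nonnegative Ricci curvature. It contains no homologically nontrivial surface, so one would have to sweep out the whole manifold. Alshawa and Cheng \cite{AC} have shown that, for general metrics on $S^3$, this cannot be done with closed curves of length controlled by volume and diameter.

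It would also be interesting to know whether the term $\Lambda\vol(M)$ in \eqref{e-main} can be removed. The second example of \S\ref{s-ex} indicates that this requires a way of extracting a closed geodesic from a three-legged junction of a minimizing surface.

\end{document}
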